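\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Mode}{\operatorname{Mod}^\pm}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\vA}{\mathcal{A}}
\newcommand{\vB}{\mathcal{B}}
\newcommand{\vC}{\mathcal{C}}
\newcommand{\vF}{\mathcal{F}}
\newcommand{\vH}{\mathcal{H}}
\newcommand{\vJ}{\mathcal{J}}
\newcommand{\vO}{\mathcal{O}}
\newcommand{\vS}{\mathcal{S}}
\newcommand{\vT}{\mathcal{T}}
\newcommand{\sm}{\setminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[A sharp criterion for geometric normal subgroups]{A sharp support criterion for geometric normal subgroups of mapping class groups}
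\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal subgroup of the extended mapping class group of a surface of finite type is geometric as soon as it has nontrivial elements supported in two disjoint, non-complementary, nonseparating subsurfaces of negative Euler characteristic. No further condition on the genus or the number of punctures is needed. This proves a conjecture of Brendle--Margalit for closed surfaces and a conjecture of McLeay for punctured surfaces. As a condition on nonseparating supports, the hypothesis is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures. We write $\Mod(\Sigma)$ for its mapping class group, $\PMod(\Sigma)$ for the subgroup fixing each puncture, and $\Mode(\Sigma)$ for the extended mapping class group. A superscript, as in $\Sigma_{k,l}^1$, counts boundary components. The \emph{abstract commensurator} $\Comm N$ of a group $N$ consists of the isomorphisms between finite index subgroups of $N$, taken up to agreement on a finite index subgroup. We call a normal subgroup $N$ of $\Mode(\Sigma)$ \emph{geometric} if the natural homomorphisms
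\[
\Mode(\Sigma)\to\Aut N\to\Comm N
\]
are isomorphisms.

Outside of low complexity, $\Mod(\Sigma)$ is geometric by work of Ivanov \cite{IV} and Korkmaz \cite{KOR}. So are the Torelli group and the Johnson kernel, by Farb--Ivanov \cite{FI}, Brendle--Margalit \cite{Sep} and Kida \cite{Kida}. The first general criterion is due to Brendle--Margalit \cite{BM}. On a closed surface they require an element supported non-peripherally in a copy of $\Sigma_{k,0}^1$ with $g\ge 3k+1$. McLeay extended this to punctured surfaces \cite{ML,MLbraid}. He requires, for every element of minimal support, enough genus and punctures to hold its support and two others, with some left over. Both papers conjecture that room for two supports should be enough.

\subsection{Main theorem on geometric normal subgroups}

A \emph{side} of $\Sigma$ is a subsurface $X$ with essential boundary such that both $X$ and its complement $X^*$ are connected and have negative Euler characteristic. Its boundary is a \emph{dividing set} in the sense of \cite{BM}. We consider sides up to isotopy, and call $X$ and $X^*$ \emph{complementary}.

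\begin{main}\label{main}
Let $N$ be a subgroup of $\Mode(\Sigma)$ that is normalised by $\Mod(\Sigma)$. Suppose that there are two disjoint, non-complementary sides, each of which supports a nontrivial element of $N$. Then every isomorphism between finite index subgroups of $N$ is conjugation by a unique element of $\Mode(\Sigma)$. In particular, if $N$ is normal in $\Mode(\Sigma)$ then $N$ is geometric.
\end{main}

The two sides need not be homeomorphic, and the two elements may be twists about their boundaries. The hypothesis forces $\chi(\Sigma)\le-3$, and there are no further exceptions.

\subsection*{The conjectures of McLeay and Brendle--Margalit}
In \cite[Section 1.1]{ML}, McLeay conjectures that his smallness condition can be replaced by the existence of two elements supported in disjoint single-boundary subsurfaces with non-isotopic boundaries. This is the case of Theorem \ref{main} in which both sides have connected boundary. One such pair suffices, and the other elements of minimal support play no role.

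Brendle--Margalit measure supports by an invariant $\hat g(N)$, recalled in Section \ref{applications}. They conjecture that their bound $g\ge3\hat g(N)+1$ can be lowered to $g\ge2\hat g(N)+1$ \cite[Conjecture 1.5]{BM}.

\begin{cor}\label{closed}
Let $\Sigma$ be closed and let $N$ be normal in $\Mode(\Sigma)$. If a nontrivial element of $N$ is supported in a side $X$ with $|\chi(X)|<|\chi(\Sigma)|/2$, then $N$ is geometric. This holds in particular if $g\ge2\hat g(N)+1$.
\end{cor}

\subsection*{The Johnson filtration}
Let $\pi_{(0)}=\pi_1(\Sigma)$ and $\pi_{(k)}=[\pi_{(0)},\pi_{(k-1)}]$. Let $\vJ_k(\Sigma)$ be the kernel of $\Mod(\Sigma)\to\Out(\pi_{(0)}/\pi_{(k)})$. McLeay showed that these groups are all geometric if $g,n\ge5$. For closed surfaces, Brendle--Margalit proved this for $g\ge7$, and Bridson--Pettet--Souto announced it for $g\ge4$, see \cite{BM}.

\begin{cor}\label{johnson}
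If $\chi(\Sigma)\le-5$ then $\vJ_k(\Sigma)$ is geometric for every $k\ge0$.
\end{cor}

\subsection{Sharpness}

Clay--Mangahas--Margalit \cite{CMM} constructed non-geometric normal subgroups from elements of large support. Their construction applies exactly when Theorem \ref{main} does not.

\begin{main}\label{sharp}
Let $\vA$ be a nonempty $\Mod(\Sigma)$-invariant set of sides. The following are equivalent.
\begin{enumerate}
\item The set $\vA$ contains two disjoint, non-complementary sides.
\item If $N$ is normal in $\Mod(\Sigma)$ and each member of $\vA$ supports a nontrivial element of $N$, then every automorphism of $N$ is conjugation by an element of $\Mode(\Sigma)$.
\end{enumerate}
\end{main}

\subsection*{Outline of the paper}
The proofs in \cite{BM,ML} compute the automorphism group of a complex of regions. Under our hypothesis that complex can be a forest, so we take a different route. We do not address the corresponding conjectures about complexes of regions.

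In Section \ref{prelim} we associate to $N$ a graph $\Gamma$ of sides. In Section \ref{limits} we apply a sequence of commensurations to the vertices of $\Gamma$ and pass to limiting laminations. The key step is Proposition \ref{key}: each set of vertices that share a limiting lamination contains a smaller such set whose boundary misses a single curve. In Section \ref{stabilisers} we deduce that commensurations take stabilisers of curves to reducible subgroups. In Section \ref{outer} we obtain an action on a graph of curves, and in Section \ref{geometric} we complete the proofs.

The use of centralisers and dividing sets follows Brendle--Margalit. Passing from sequences of curves to laminations is an idea familiar from the Kobayashi--Luo argument in \cite{MM1} and from Bowditch \cite{Bow}.

\section{Preliminary results}\label{prelim}

Assume the hypothesis of Theorem \ref{main}, and fix a finite area hyperbolic metric on $\Sigma$. A \emph{curve} is a simple closed geodesic. Two multicurves \emph{cross} if they have positive intersection number, and otherwise they \emph{miss} each other. A \emph{region} is a component of the complement of a multicurve. Regions are therefore open, and from now on we regard sides as regions. A region containing no curve is a \emph{pair of pants}; its ends may be punctures. By change of coordinates, every permutation of the boundary curves of a side is induced by an element of $\PMod(\Sigma)$ preserving that side.

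\subsection{Pure subgroups}
Let $P$ be the kernel of the action of $\PMod(\Sigma)$ on $H_1(\Sigma;\mathbb Z/3)$. For $E\le P$, the \emph{canonical reduction system} $\sigma(E)$ consists of the curves fixed by $E$ that miss every curve fixed by $E$. We call $E$ \emph{reducible} if $\sigma(E)\neq\emptyset$. If $E$ is normal in $E'\le P$ then $\sigma(E)\subseteq\sigma(E')$. A group of mapping classes is \emph{large} if it contains two independent pseudo-Anosov elements. We use the following standard facts. See Ivanov \cite{IvBook} for the first three and Bonatti--Paris \cite{BP} for the last.

\begin{enumerate}[label=(P\arabic*)]
\item If a nonzero power of $f\in P$ preserves a multicurve, then $f$ preserves each of its curves and complementary regions. It acts on each region trivially or with infinite order. If it acts trivially on all of them, it is a multitwist.
\item On each region of $\Sigma\sm\sigma(E)$, the image of $E\le P$ is trivial, or generated by a pseudo-Anosov element, or large.
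\item A large group commutes with no element of infinite order, and preserves no nonempty finite set of minimal geodesic laminations. A nontrivial torsion-free group normalised by a large group is large.
\item Roots in $P$ are unique.
\end{enumerate}

A nontrivial element supported in a side has infinite order. Hence $N\cap P$ also satisfies the hypothesis of Theorem \ref{main}. \emph{Until Section \ref{geometric} we replace $N$ by $N\cap P$}, and we set $G=\Comm N$.

The group $G$ acts on commensurability classes of subgroups of $N$, and so does $\Mod(\Sigma)$ through its image in $G$. We write $\beta E$ for the image of the class of $E$ under $\beta\in G$. By (P1) and (P4), both $\sigma(E)$ and the centraliser $C_N(E)$ depend only on the class of $E$. The action of $G$ respects intersections and centralisers.

\subsection{Active sides}
For a region $R$, let $N_R$ be the group of elements of $N$ supported in $R$. Call $R$ \emph{active} if $N_R\ne1$. Call $R$ \emph{full} if some element of $N$ preserves $R$ and acts nontrivially on it. The first part of the next lemma is the commutator trick used in \cite{BM}.

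\begin{lem}\label{active}
\begin{enumerate}
\item If $R$ is full then $N_R$ is large on $R$.
\item If $Y$ is an active side then $\sigma(N_Y)=\partial Y$ and $C_N(N_Y)=N_{Y^*}$. If $Y$ is full, then $N_{Y^*}$ is also the centraliser of the commutator subgroup of any finite index subgroup of $N_Y$.
\item A region that properly contains an active side is full.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $f\in N$ preserves $R$ and moves a curve $a\subset R$. Then $[f,T_a]=T_{f(a)}T_a^{-1}$ lies in $N_R$ and is nontrivial on $R$. The image of $N_R$ is normalised by $\PMod(R)$, so (P3) gives (1).

If $Y$ is full, (2) follows from (1) and (P3). Otherwise $N_Y$ consists of multitwists about $\partial Y$. Every boundary curve occurs, since these curves can be permuted. So $C_N(N_Y)$ is the stabiliser of $\partial Y$ in $N$, and this group acts trivially on $Y$. This proves (2).

A region that properly contains $Y$ contains a curve of $\sigma(N_Y)$, so $N_Y$ acts nontrivially on it. This proves (3).
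\end{proof}

\subsection{The graph of sides}
Join two disjoint active sides $X$ and $Y$ by an edge if $\Sigma\sm\overline{X\cup Y}$ is a pair of pants. Let $\Gamma$ be the resulting graph, with isolated vertices discarded. We speak of a \emph{puncture edge} if the pair of pants is a once-punctured annulus, and of a \emph{pants edge} otherwise. If $v$ is a vertex of $\Gamma$ then $v^*$ is full.

We will use the following observation twice.
\begin{itemize}
\item[$(\dagger)$] Let $Q$ be a region other than a pair of pants, with distinct boundary curves $b_1,b_2$. Then $Q$ contains a pair of pants adjacent to $b_1$ whose complement in $Q$ is connected and adjacent to $b_2$.
\end{itemize}
Indeed, if $Q$ has positive genus, take a neighbourhood of $b_1$ and a nonseparating arc. Otherwise, enclose $b_1$ together with another end of $Q$, leaving an end at $b_2$ outside.

\begin{lem}\label{edge}
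If $X$ and $Y$ are disjoint, non-complementary active sides, then $\Gamma$ has an edge. If $X\cup Y$ contains every puncture, then $\Gamma$ has a pants edge.
\end{lem}

\begin{proof}
Each component of $\Sigma\sm\overline{X\cup Y}$ is adjacent to both $X$ and $Y$, because $X^*$ and $Y^*$ are connected. Choose one such component $Q$. Add to $X$ either $Q$ itself, if it is a pair of pants, or the pair of pants given by $(\dagger)$ with $b_1\subset\partial X$ and $b_2\subset\partial Y$. The complement of the result is a side containing $Y$. It is therefore active and adjacent to $X$.
\end{proof}

\section{Limits of dividing sets}\label{limits}

Let $\vH$ be the set of sides $Y$ such that $Y$ and $Y^*$ are active and at least one of them is full. It contains the vertices of $\Gamma$. We do not yet know that commensurations take sides to sides, but we can associate a multicurve to the image of a side.

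\subsection{The image of a dividing set}
For $\beta\in G$ and $Y\in\vH$, set $\delta(\beta,Y)=\sigma(\beta N_Y)$.

\begin{lem}\label{delta}
The multicurve $\delta(\beta,Y)$ is nonempty and equal to $\delta(\beta,Y^*)$. A twist $T_w$ fixes $\beta N_Y$ if and only if $w$ misses $\delta(\beta,Y)$. Only finitely many classes $\beta N_Y$ give the same multicurve.
\end{lem}

\begin{proof}
We treat $Y$ and $Y^*$ together, and assume that $Y$ is full. Let $A$ be the image under $\beta$ of a finite index subgroup of $N_Y$. Put $A'=[A,A]$, $B=C_N(A')$ and $\delta=\sigma(A')$. By Lemma \ref{active}, $B$ represents $\beta N_{Y^*}$ and $C_N(B)$ represents $\beta N_Y$.

The group $A$ preserves $\delta$. If $A'$ is nontrivial on a region of $\Sigma\sm\delta$, then the image of $A$ there is nonabelian and contains a pseudo-Anosov element. Hence $A$ and $A'$ are both large there. Let $R_1,\dots,R_k$ be these regions. By (P3),
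\begin{equation}\label{B}
B=\{f\in N : f \text{ preserves }\delta\text{ and acts trivially on }R_1,\dots,R_k\}.
\end{equation}
As $A'$ and $B$ are nontrivial, $\delta\ne\emptyset$. Moreover, $\delta$ determines $B$ and $C_N(B)$ up to finitely many choices.

If $w$ misses $\delta$ then $T_w$ normalises $B$ and $C_N(B)$, so $w$ misses $\sigma(A)$. Thus $\sigma(A)\subseteq\delta$. Equality holds because $A'$ is normal in $A$. If $w$ crosses $\delta$ then $T_w$ moves $\sigma(A)$, so it fixes neither the class of $A$ nor that of $B$.

It remains to see that $\sigma(B)=\delta$. If $Y^*$ is full this follows by symmetry, since a multicurve is determined by the curves that miss it. Otherwise $B$ is abelian. By \eqref{B} and Lemma \ref{active}(1), it then consists of multitwists about $\sigma(B)\subseteq\delta$. If $w$ misses $\sigma(B)$ then $T_w$ centralises $B$, so $w$ misses $\delta$. Hence $\sigma(B)=\delta$.
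\end{proof}

\begin{lem}\label{two}
Let $\beta\in G$. If $u$ and $v$ are adjacent in $\Gamma$, then $\delta(\beta,u)$ misses $\delta(\beta,v)$. If $u$ and $u'$ are distinct neighbours of $v$, then every curve that misses $\delta(\beta,u)$ and $\delta(\beta,u')$ also misses $\delta(\beta,v)$.
\end{lem}

\begin{proof}
The first statement holds because $N_u$ and $N_v$ commute.

Let $E=N_{u^*}\cap N_{u'^*}$, which contains $N_v$. We claim that $E$ preserves $\partial v$. If not, then some curve in the closure of the support of an element of $E$ crosses $\partial v$. This curve is disjoint from $u$ and $u'$. Any of its arcs in $v^*$ lies in the pair of pants between $v$ and $u$, and also in the one between $v$ and $u'$. An essential arc of $v^*$ lying in such a pair of pants determines it. So $u=u'$, a contradiction.

Thus $N_v$ is normal in $E$, and $\delta(\beta,v)\subseteq\sigma(\beta E)$. If $w$ misses $\delta(\beta,u)$ and $\delta(\beta,u')$, then $T_w$ fixes $\beta E$ by Lemma \ref{delta}. Hence $w$ misses $\sigma(\beta E)$.
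\end{proof}

\subsection{Limiting laminations}
Let $(\beta_m)$ be a sequence in $G$, and write $\delta_m(v)=\delta(\beta_m,v)$. We always pass to a subsequence so that, for every vertex $v$, the multicurves $\delta_m(v)$ converge in the Hausdorff topology to a geodesic lamination $\Lambda(v)$. See \cite{CB} for background on laminations.

Let $M(v)$ be the set of minimal sublaminations of $\Lambda(v)$ other than isolated closed leaves. It has at most $3g-3+n$ elements. It is empty if and only if $\delta_m(v)$ is eventually constant.

For each minimal lamination $\mu$ we fix a \emph{test curve} $w_\mu$. If $\mu$ is a curve then $w_\mu=\mu$. Otherwise $w_\mu$ is any curve in the region filled by $\mu$.

\begin{lem}\label{spread}
Let $\mu\in M(v)$. Then $w_\mu$ crosses $\delta_m(v)$ for all large $m$. If $u$ is adjacent to $v$ and $\mu\notin M(u)$, then $w_\mu$ misses $\delta_m(u)$ for all large $m$. There is at most one such neighbour $u$.
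\end{lem}

\begin{proof}
By Lemma \ref{two}, no leaf of $\Lambda(u)$ crosses $\mu$.

Suppose that $\mu$ is a curve. A multicurve that misses $\mu$ meets the standard collar of $\mu$ at most in $\mu$ itself. Since $\mu$ is not isolated in $\Lambda(v)$, the first statement follows. If infinitely many $\delta_m(u)$ cross $\mu$, then $\Lambda(u)$ contains $\mu$ and has points at every small distance from it. Hence $\mu\in M(u)$.

Suppose instead that $\mu$ fills a region $W$. Then $w_\mu$ crosses $\mu$, which gives the first statement. If infinitely many $\delta_m(u)$ cross $w_\mu$, then a leaf of $\Lambda(u)$ enters $W$. The components of $W\sm\mu$ are ideal polygons, once-punctured ideal polygons and crowns. So this leaf lies in $\mu$ or accumulates on it, and again $\mu\in M(u)$.

The last statement now follows from Lemma \ref{two}.
\end{proof}

\subsection{Blocks}
Fix a connected subgraph $\Delta$ of $\Gamma$. For a set $\vS$ of its vertices, let $\partial\vS$ be the set of vertices outside $\vS$ that are adjacent in $\Delta$ to a vertex of $\vS$. A \emph{block} is a connected component of a set $\{v\in\Delta:\mu\in M(v)\}$, for some sequence $(\beta_m)$ and some $\mu$. By Lemma \ref{spread}, each vertex of a block has at most one neighbour outside the block. For a curve $w$, let $Z_w$ be the set of vertices of $\Gamma$ whose boundaries miss $w$.

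\begin{prop}\label{key}
Every block contains a block $\vB$ such that $\partial\vB\subseteq Z_w$ for some curve $w$.
\end{prop}

\begin{proof}
Let $\vB_0$ be a block and fix $v_0\in\vB_0$. For a set $F$ of vertices, let $G_F$ be the subgroup of $G$ fixing the class of $N_z$ for every $z\in F$. Let $\vF$ be the family of connected sets $\vS$, with $v_0\in\vS\subseteq\vB_0$, such that
\[
\text{for every finite }F\subseteq\partial\vS,\text{ the $G_F$-orbit of the class of $N_{v_0}$ is infinite.}
\]

Every block $\vS$ with $v_0\in\vS\subseteq\vB_0$ belongs to $\vF$. To see this, let $\vS$ be defined by $(\beta_m)$ and $\mu$, and let $F\subseteq\partial\vS$ be finite. For large $m$, the curve $w_\mu$ crosses $\delta_m(v_0)$ and misses $\delta_m(z)$ for all $z\in F$. By Lemma \ref{delta}, the element $\beta_m^{-1}T_{w_\mu}\beta_m$ lies in $G_F$. Its powers take $N_{v_0}$ to distinct classes.

Next, consider a chain in $\vF$, and let $\vS$ be the component of its intersection that contains $v_0$. A vertex of $\partial\vS$ does not lie in the intersection. It therefore lies in the boundary of every sufficiently small member of the chain. Hence each finite subset of $\partial\vS$ lies in the boundary of one member, and $\vS\in\vF$. By Zorn's lemma, $\vF$ has a minimal element $\vB$.

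Exhaust $\partial\vB$ by increasing finite sets $F_m$. Choose $\gamma_m\in G_{F_m}$ so that the classes $\gamma_mN_{v_0}$ are pairwise distinct, and form the sets $M(v)$ for the sequence $(\gamma_m)$. By Lemma \ref{delta} there is some $\mu\in M(v_0)$. For $z\in\partial\vB$ we have $\delta(\gamma_m,z)=\partial z$ for large $m$, so $M(z)=\emptyset$. The block of $\mu$ containing $v_0$ therefore lies in $\vB$, and by minimality it equals $\vB$. Lemma \ref{spread} now shows that $w_\mu$ misses $\partial z$ for every $z\in\partial\vB$.
\end{proof}

\section{Stabilisers of outer curves}\label{stabilisers}

A \emph{$2$-curve} is a curve bounding a twice-punctured disc. A curve $c$ is \emph{outer} if it is nonseparating or a $2$-curve. In this case let $V_c$ be the region of $\Sigma\sm c$ that is not a twice-punctured disc, and let $N_c$ be the stabiliser of $c$ in $N$. If $V_c$ is full then $c$ is the only curve fixed by $N_c$.

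Let $\{X,Y\}$ be an edge of $\Gamma$. If $g\ge1$ then some nonseparating curve misses $\partial X$. If $n\ge3$ then $X^*$ or $Y^*$ contains a $2$-curve. By Lemma \ref{active}(3), $V_c$ is therefore full for every outer curve $c$, except possibly for $2$-curves when $n=2$.

\begin{prop}\label{reducible}
Let $c$ be an outer curve such that $V_c$ is full. If $n=2$ and $c$ is a $2$-curve, assume also that $\Gamma$ has a pants edge. Then $\alpha N_c$ is reducible for every $\alpha\in G$.
\end{prop}

It is enough to treat one curve in each $\Mod(\Sigma)$-orbit. Let $\alpha$ be defined on a finite index subgroup $D$ of $N$. In this section $M(v)$ always refers to the sequence $\beta_m=\alpha T_c^m$. By Lemma \ref{delta}, $M(v)\neq\emptyset$ if and only if $\partial v$ crosses $c$. Since $N_c$ commutes with $T_c$, we have
\begin{equation}\label{equiv}
M(kv)=\alpha(k)M(v)\qquad\text{for all }k\in N_c\cap D.
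\end{equation}
The group $\alpha(N_c\cap D)$ is nonabelian, so it is either reducible or large. By (P3), it suffices to prove the following.
\begin{itemize}
\item[$(*)$] For some nontrivial normal subgroup $K$ of $N_c$, the group $\alpha(K\cap D)$ preserves a nonempty finite set of minimal laminations.
\end{itemize}

\subsection{The case with a pants edge}
Let $\{X,Y\}$ be a pants edge, labelled so that the pair of pants has two boundary curves on $X$. Let $\Delta$ be the union of the $\PMod(\Sigma)$-translates of this edge.

\begin{lem}\label{connected}
The graph $\Delta$ is connected.
\end{lem}

\begin{proof}
We must show that the subgroup $H$ generated by the stabilisers of $X$ and $Y$ in $\PMod(\Sigma)$ is the whole group. Call a simple loop \emph{adapted} if it is disjoint from $\partial X$, or crosses it in exactly two points lying on distinct curves. The stabiliser of $X$ acts transitively on the arcs of $X^*$ that join distinct boundary curves. So each adapted curve misses $\partial X$ or an $H$-translate of $\partial Y$, and its twist lies in $H$.

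In particular, $H$ contains the push of any puncture along an adapted loop. These loops generate the fundamental group, since simple arcs between distinct boundary curves generate the fundamental groupoids of $X$ and $X^*$. By the Birman exact sequence, $H$ contains the kernel of $\PMod(\Sigma)\to\Mod(\Sigma_{g,0})$.

Now view $\Sigma_{g,0}$ as the double of a disc with $g$ holes in a horizontal row. Its mapping class group is generated by the twists about the Lickorish curves \cite{FM}. These are the boundaries of the holes, the doubles of the segments between consecutive holes, and the doubles of the segments running down from each hole to the outer boundary. Suppose that $X$ has genus $h$ and $b\ge2$ boundary curves. Cut the disc along two vertical segments into a left part with $h$ holes, a middle part with $b-1$ holes, and a right part. Up to homeomorphism, $X$ is the union of both sheets of the left part and the upper sheet of the middle part. In this picture every Lickorish curve is isotopic to an adapted curve. Hence $H$ surjects onto $\Mod(\Sigma_{g,0})$.
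\end{proof}

The map $v\mapsto\partial v$ lets us speak of subsets of $\Delta$ that are bounded in the curve graph $\vC(\Sigma)$. We need three facts about $\vC(\Sigma)$. Here $d_U$ is the subsurface projection distance, and a multicurve \emph{cuts} $U$ if its projection to $U$ is nonempty.
\begin{itemize}
\item The complement of any ball in $\vC(\Sigma)$ is connected when $3g-3+n\ge2$. This is due to Rafi--Schleimer \cite[Proposition 4.1]{RS}, using a theorem of Gabai \cite{Gabai}. See also Wright \cite[Theorem 1.1]{Wright}.
\item Suppose that $\partial U$ cuts $U'$, that $\partial U'$ cuts $U$, and that $x$ cuts both. If $d_U(x,\partial U')\ge10$ then $d_{U'}(x,\partial U)\le4$. This is Behrstock's inequality \cite{Beh}, with the constants of \cite{Man}.
\item If every vertex of a geodesic of $\vC(\Sigma)$ cuts a proper region $U$, then its projection to $U$ has uniformly bounded diameter \cite[Theorem 3.1]{MM2}.
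\end{itemize}
The next proof uses a chain of overlapping regions, in the manner of Clay--Leininger--Mangahas \cite{CLM}.

\begin{lem}\label{unbounded}
Every block of $\Delta$ is unbounded.
\end{lem}

\begin{proof}
Fix a large constant $C$. We build a path $v_0,v_1,\dots$ in the block, and write $U_t=v_t^*$. The stabiliser of $v_t$ permutes the curves of $\partial v_t$ transitively and contains a pseudo-Anosov element of $U_t$. At most one neighbour of $v_t$ lies outside the block. So for $t\ge1$ we may choose $v_{t+1}$ such that
\[
d_{U_t}(\partial v_{t-1},\partial v_{t+1})\ge C,
\]
and such that $\partial v_{t+1}$ omits a curve of $\partial v_t$ that has been present for the longest time. A dividing set has at most $g+1$ curves. Hence no curve belongs to more than $g+2$ consecutive boundaries.

We claim that if $r<t$ then $\partial v_t$ cuts $U_r$ and $d_{U_r}(\partial v_{r+1},\partial v_t)\le4$. This is clear for $t=r+1$. If it holds for the pair $(r+1,t)$, then $d_{U_{r+1}}(\partial v_r,\partial v_t)\ge C-4$. So $\partial v_t$ crosses $\partial v_r$, and Behrstock's inequality gives the claim for $(r,t)$. Together with the same argument in the reverse direction, this gives
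\begin{equation}\label{proj}
d_{U_r}(\partial v_s,\partial v_t)\ge C-8\qquad\text{for }s<r<t.
\end{equation}

Take a geodesic from a curve of $\partial v_0$ to a curve of $\partial v_m$. For each $0<r<m$, it has a vertex that does not cut $U_r$. Suppose that a curve $x$ cuts neither $U_s$ nor $U_t$, where $s<t$. By \eqref{proj}, it cuts none of $U_s,\dots,U_t$. It thus lies in the closure of each of $v_s,\dots,v_t$. Consecutive sides are disjoint, so $x$ belongs to all of their boundaries. The geodesic therefore has at least $(m-1)/(g+2)$ vertices.
\end{proof}

\begin{lem}\label{cobounded}
Every block of $\Delta$ has bounded complement.
\end{lem}

\begin{proof}
By Proposition \ref{key} it suffices to treat a block $\vB$ with $\partial\vB\subseteq Z_w$.

For each curve $x$, choose a set $\Delta_x$ of translates of $X$ that is a single orbit of the stabiliser of $x$. Do this $\PMod(\Sigma)$-equivariantly. Stabilisers of curves are finitely generated, and there are finitely many orbits of pairs of disjoint curves. So by Lemma \ref{connected} there is a constant $L$ with the following property. If $x$ misses $y$, then any two vertices of $\Delta_x\cup\Delta_y$ are joined by a path in $\Delta$ whose boundary curves stay within distance $L$ of $x$.

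Every vertex of $\Delta$ lies in or is adjacent to some $\Delta_x$. The complement of the ball of radius $L+1$ about $w$ is connected. Hence all vertices sufficiently far from $w$ lie in one component of $\Delta\sm Z_w$. This component meets $\vB$ by Lemma \ref{unbounded}. It avoids $\partial\vB$, so it lies in $\vB$.
\end{proof}

By Lemma \ref{cobounded}, any finitely many elements of $\bigcup_{v\in\Delta}M(v)$ belong to a single set $M(u)$. This union therefore has at most $3g-3+n$ elements. It is nonempty, since some $\partial v$ crosses $c$. By \eqref{equiv}, $(*)$ holds with $K=N_c$. This proves Proposition \ref{reducible} when $\Gamma$ has a pants edge.

\subsection{The case without pants edges}
Assume now that $\Gamma$ has no pants edge. Let $\{X,Y\}$ be a puncture edge, and let $p$ be the puncture between $X$ and $Y$. In the surface $\Sigma'=\Sigma\cup\{p\}$, the sides $X$ and $Y$ become complementary, with common boundary $d$.

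Give $\Sigma'$ a hyperbolic metric. The lifts of $d$ cut $\mathbb H^2$ into \emph{tiles}, and we let $\vT$ be the dual tree. By Kent--Leininger--Schleimer \cite{KLS}, the fibre over $d$ of the forgetful map of curve complexes is equivariantly isomorphic to $\vT$. Concretely, a multicurve of $\Sigma$ lying over $d$ is specified by the tile containing the base lift of $p$. We label each tile by the corresponding side not containing $p$. This makes $\vT$ a subgraph of $\Gamma$.

Suppose that $c$ is an outer curve of $\Sigma'$ that crosses $d$. Let $V'$ be its complement, with the twice-punctured disc removed if $c$ is a $2$-curve. Let $\Omega$ be a component of the preimage of $V'$ in $\mathbb H^2$. Placing $p$ in $\Omega$ makes $c$ an outer curve of $\Sigma$ of the same type. Let $\Delta$ be the subtree of tiles that meet $\Omega$. Then $M(v)\neq\emptyset$ for all $v\in\Delta$.

The point-pushing group $H=\pi_1(V',p)$ preserves $\Delta$, and $\overline\Omega$ is the convex hull of its limit set. Put $K=N\cap H$. The group $N_c$ normalises $H$, and by (P3) does not commute with it. Hence $K\supseteq[N_c,H]$ is a nontrivial normal subgroup of both $N_c$ and $H$. By \eqref{equiv}, $(*)$ will follow from
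\begin{equation}\label{common}
\bigcap_{v\in\Delta}M(v)\ne\emptyset .
\end{equation}

\subsection*{Two special cases}
Suppose that we want $c$ to be a $2$-curve, and that $X$ and $Y$ both contain punctures. Let $c$ surround an arc from a puncture of $X$ to a puncture of $Y$ that crosses $d$ once. For $v\in\Delta$, the curve $c$ cuts off from $v^*$ a once-punctured disc not containing $p$. Removing this disc from $v^*$ gives a side $u$ whose boundary misses $c$. This side has the same topological type as the neighbours of $v$ in $\Delta$, so it is a neighbour of $v$ in $\Gamma$. Since $M(u)=\emptyset$, Lemma \ref{spread} gives $M(v)\subseteq M(v')$ for every other neighbour $v'$. So $M$ is constant on $\Delta$, and \eqref{common} holds.

Next, suppose that $c$ is a $2$-curve and that twice-punctured discs are active. Then $N_c\cap D$ has a power of $T_c$ in its centre. Its image under $\alpha$ is not large, and so it is reducible.

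\subsection*{The choice of curve}
In the remaining cases we choose $c$ as follows. Let $b$ be the number of curves in $d$.
\begin{enumerate}[label=(\alph*)]
\item For a nonseparating curve with $b\ge2$, let $c$ cross two curves of $d$ once each and miss the others.
\item For a nonseparating curve with $b=1$, let $c$ be the union of an essential arc in $X$ and one in $Y$, at least one of them nonseparating.
\item For a $2$-curve we have $n\ge3$. We may assume that $X$ has no punctures and that $Y$ is not a twice-punctured disc. Let $c$ surround an arc between two punctures of $Y$ that meets $X$ in one nonseparating arc. If $b\ge2$, take this last arc to join distinct curves of $d$.
\end{enumerate}
In each case the components of $V'\sm d$ have infinite fundamental group, and they are connected to one another across arcs of $d\cap V'$.

Furthermore, every closed curve of $d\cap V'$ borders a component with nonabelian fundamental group. This could fail only in (a), with $X$ and $Y$ both unpunctured pairs of pants. Their boundaries would then be $a_1,a_2,a_3$ and $a_1,a_2,a_3'$. Comparing a multitwist in $N_X$ with a conjugate in $N_Y$ would give $T_{a_3}^kT_{a_3'}^{-k}\in N$ for some $k\neq0$. The annulus containing $p$ would be an active side, and Lemma \ref{edge} would give a pants edge.

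Thus an $H$-orbit of edges coming from an arc of $d\cap V'$ occurs infinitely often at each of its endpoints. One coming from a closed curve occurs infinitely often at one of its endpoints. A vertex of a block has at most one neighbour outside the block, so \emph{every block contains vertices and edges from every $H$-orbit}.

A \emph{half-tree} is a component of the complement of an edge of $\Delta$.

\begin{lem}\label{half}
Every block of $\Delta$ contains a half-tree.
\end{lem}

\begin{proof}
By Proposition \ref{key} it suffices to treat a block $\vB$ with $\partial\vB\subseteq Z_w$. If $Z_w\cap\vT$ is nonempty, then $T_w$ acts on $\vT$ with this set as its fixed subtree. So each component of $\Delta\sm Z_w$ contains a half-tree, and it lies in $\vB$ if it meets $\vB$. We need only rule out the possibility that $\vB\cup\partial\vB\subseteq Z_w$. Suppose that this holds.

Let $\bar w$ be the image of $w$ in $\Sigma'$. It is not peripheral, since $T_w$ would then act as a parabolic element of $\pi_1(\Sigma')$ and fix only one tile. So $\bar w$ is a curve that misses $d$. The curve $w$ is specified by a component $\Omega_w$ of the complement of the lifts of $\bar w$, and each tile in $Z_w$ has closure meeting $\overline\Omega_w$.

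Since $\bar w\ne c$, the curve $\bar w$ meets $V'$. Hence some lift $\tilde w$ either meets $\Omega$ inside a tile $\tau\in\vB$, or is the geodesic between two adjacent tiles of $\vB$. Let $\Pi$ be the open half-plane bounded by $\tilde w$ that does not contain $\Omega_w$. We will find a tile of $\vB\cup\partial\vB$ whose closure lies in $\Pi$, which is a contradiction.

In the second case, one of the two tiles lies in $\Pi$, and any other neighbour of it will do. In the first case, $\Pi$ meets $\Omega$, so its open interval at infinity contains a limit point of $H$. Therefore the convex set $\Pi\cap\Omega$ meets a lift of $d$. Since it also meets $\tau$, it meets a boundary geodesic of $\tau$. This geodesic is disjoint from $\tilde w$, and the tile beyond it is as required.
\end{proof}

We now prove \eqref{common}. Fix $v_0\in\Delta$ and $\mu\in M(v_0)$. By Lemma \ref{half}, $\mu\in M(v)$ for all $v$ in some half-tree. The group $K\cap D$ has the same limit set as $H$, so the orbit of $v_0$ under it enters every half-tree. As $\Delta$ has no leaves, for each $r$ there is $k_r\in K\cap D$ such that $\mu\in M(v)$ for all $v$ within distance $r$ of $k_rv_0$. By \eqref{equiv}, $\alpha(k_r)^{-1}\mu\in M(v)$ for all $v$ within distance $r$ of $v_0$. Since $M(v_0)$ is finite, some lamination occurs for infinitely many $r$. This gives \eqref{common}, and completes the proof of Proposition \ref{reducible}. \qed

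\section{The graph of outer curves}\label{outer}

In this section we show that $G$ acts on a graph of curves. We first deal with the exception in Proposition \ref{reducible}.

\subsection{Surfaces with two punctures}
We say that $\beta\in G$ \emph{takes} $Z\in\vH$ to a side $Z'$ if $\beta N_Z$ and $\beta N_{Z^*}$ are the classes of $N_{Z'}$ and $N_{Z'^*}$.

\begin{lem}\label{sides}
Let $\beta\in G$ and $Z\in\vH$, with $Z^*$ full. Then $\delta(\beta,Z)=\partial R$ for a full region $R$, and $\beta N_Z$ is represented by the group $B$ of elements of $N$ that preserve $R$ and act trivially on it. If $Z$ is also full, then $\beta$ takes $Z$ to a side.
\end{lem}

\begin{proof}
We use the notation of the proof of Lemma \ref{delta}, with $Y=Z^*$. Each $N_{R_i}$ commutes with $B$, so the groups $N_{R_i}\cap A$ are commuting nonabelian normal subgroups of $A$. By (P3), a finite index subgroup of $N_{Z^*}$ does not have two such subgroups. So there is just one region $R=R_1$.

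If $A$ acted nontrivially on another region $Q$ of $\Sigma\sm\delta$, it would not commute with $N_Q\subseteq B$. Thus $A'$ is supported in $R$, and $\delta=\partial R$. The first statement now follows from \eqref{B}.

If $Z$ is full, then by symmetry $\delta$ is also the boundary of a second region. The two regions are complementary sides.
\end{proof}

\begin{lem}\label{twopunctures}
Suppose that $n=2$, that $c$ is nonseparating, and that $\alpha N_c$ fixes a $2$-curve for some $\alpha\in G$. Then $\Gamma$ has a pants edge.
\end{lem}

\begin{proof}
Note that $g\ge2$. Suppose that there is no pants edge, and let $\{X,Y\}$ be a puncture edge. We claim that every $\beta\in G$ takes each $Z\in\{X,Y\}$ to a side.

By Lemma \ref{sides} we may assume that $Z$ is not full. Then $B$ consists of multitwists, and $\sigma(B)=\partial R$. If $R$ is a side we are done. If $\Sigma\sm R$ is a single curve, then $N$ contains powers of nonseparating twists. Lemma \ref{edge}, applied to a one-holed torus and a nonseparating twice-punctured annulus, then gives a pants edge.

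In the remaining case the closed set $\Sigma\sm R$ has distinct components $D_1$ and $D_2$. If some component is a single curve, let it be $D_1$. Choose curves $b_i\subseteq D_i\cap\partial R$. Take a pair of pants $Q\subset R$ as in $(\dagger)$. If $D_1=b_1$, take $Q$ instead to be adjacent to both sides of $b_1$. Let $W$ be the component of $\Sigma\sm(\overline Q\cup D_1)$ that contains $R\sm\overline Q$. Then $W$ is a side, $\partial W$ misses $\partial R$, and we have $b_2\subset W$ and $b_1\subset W^*$. So $B$ preserves $W$ and $W^*$ and acts nontrivially on both.

By Lemma \ref{sides}, $\beta^{-1}$ takes $W$ to a side $W'$. The group $N_Z$ preserves $\partial W'$ but lies in neither $N_{W'}$ nor $N_{W'^*}$. Hence $\partial Z$ misses $\partial W'$ and has a curve in each of $W'$ and $W'^*$. It follows that $\partial Z$ is disconnected and that $Z$ contains a curve. Since $Z$ has at most one puncture, it has positive genus or at least three boundary curves.

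Let $U$ be the union of $Z$ with the punctured annulus between $X$ and $Y$, attached along a curve $a$. There is a nonseparating arc in $Z$ with no endpoint on $a$. Removing a neighbourhood of it from $U$ leaves a side that contains $a$ and whose boundary misses $\partial Z$. This side is full, because $N_Z$ acts nontrivially on it. It forms a pants edge with $U^*$. This contradiction proves the claim.

Finally, translate the edge so that $c\subset\overline X$. Then $N_Y\subsetneq N_{X^*}\subseteq N_c$. Let $\alpha$ take $X$ and $Y$ to $X'$ and $Y'$. Then $N_{Y'}\subsetneq N_{X'^*}$ and $N_{X'}\subsetneq N_{Y'^*}$, so by Lemma \ref{active} the sides $X'$ and $Y'$ are disjoint and non-complementary. The side $X'^*$ is full and $N_{X'^*}$ fixes a $2$-curve, so both punctures lie in $X'$. Lemma \ref{edge} gives a pants edge, a contradiction.
\end{proof}

\subsection{The action on outer curves}
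Let $\vO$ be the set of all outer curves, with one exception. If $n=2$ and no $\alpha N_c$ with $c$ nonseparating fixes a $2$-curve, let $\vO$ be the set of nonseparating curves. Then $V_c$ is full for all $c\in\vO$. By Lemma \ref{twopunctures}, Proposition \ref{reducible} applies to every $c\in\vO$.

\begin{lem}\label{action}
There is an action of $G$ on $\vO$ such that $\alpha N_c$ is the class of $N_{\alpha c}$.
\end{lem}

\begin{proof}
Let $c\in\vO$ and $s\in\sigma(\alpha N_c)$. Suppose that $\alpha N_c$ fixes no outer curve. Then $s$ separates, and both of its sides $S$ and $S^*$ contain outer curves. So $\alpha N_c$ acts nontrivially on both, and both are full. Since $\alpha N_c$ normalises $N_S$, the group $N_c$ preserves $\delta(\alpha^{-1},S)$. This multicurve must therefore be $c$. The nonabelian groups $\alpha^{-1}N_S$ and $\alpha^{-1}N_{S^*}$ are then both large on $V_c$. This is impossible, as they commute.

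Thus $\alpha N_c$ fixes an outer curve $c'$, and $c'\in\vO$ by the definition of $\vO$. The group $\alpha^{-1}N_{c'}$ is reducible and virtually contains $N_c$, so it fixes $c$. Hence $\alpha N_c$ is the class of $N_{c'}$.
\end{proof}

\begin{prop}\label{disjoint}
The action of $G$ on $\vO$ preserves disjointness.
\end{prop}

\begin{proof}
For distinct $c,c'\in\vO$, write $c\perp c'$ if $c'$ is fixed by every $\psi\in G$ that is the identity on a finite index subgroup of $N_c$. This relation is $G$-invariant. Taking $\psi=T_c$ shows that it implies disjointness. We prove the converse. Let $c$ and $c'$ be disjoint and let $\psi$ be as above. Since $\psi c=c$, it is enough to show that $\psi c'\in\{c,c'\}$.

\emph{Step 1.} Suppose that $\Sigma\sm(c\cup c')$ consists of one region $W$ together with the discs bounded by any $2$-curves among $c,c'$. Suppose also that some $Z\in\vH$ has $\partial Z\ne c$ and that $\partial Z$ misses $c$ and $c'$. We show that $c\perp c'$.

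One of $N_Z$ and $N_{Z^*}$ lies in $N_c$ and the other is its centraliser, so $\psi$ fixes both classes. One of them also lies in $N_{c'}$, hence in $N_{\psi c'}$. Thus $\psi c'$ misses $\partial Z$. If $\partial Z$ has a curve in $W$, apply this to the translates of $Z$ by mapping classes supported in $W$. Their boundaries fill $W$, so $\psi c'\in\{c,c'\}$. Otherwise $\partial Z=c'$ is a $2$-curve, and $N_{c'}$ is itself one of the two classes fixed by $\psi$.

Let $\{X,Y\}$ be an edge of $\Gamma$. By change of coordinates, a suitable $Z$ exists in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item The multicurve $c\cup c'$ is nonseparating. Indeed, a pants decomposition containing $\partial X$ includes $g$ curves whose union is nonseparating.
\item One curve is nonseparating, the other is a $2$-curve, and $n\ge3$. Take $Z\in\{X^*,Y^*\}$ containing a $2$-curve, and extend this curve and $\partial Z$ to a pants decomposition.
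\item The genus is zero. Take $Z=X$, with $c\subset X^*$ and $c'\subset\overline X$.
\end{enumerate}
The conclusion $c\perp c'$ in (ii) also holds when $n=2$ and $\vO$ contains the $2$-curves. In that case some element of $G$ takes a nonseparating curve to a $2$-curve. No two $2$-curves are disjoint, so it takes a pair of type (i) to a pair of type (ii).

\emph{Step 2.} Suppose that the curves $x\in\vO$ with $c\perp x$ and $c'\perp x$ fill each region of $\Sigma\sm(c\cup c')$ that is not a pair of pants. Each such $x$ is fixed by $\psi$, so $\psi c'$ misses it. In the cases below both $c$ and $c'$ border one of these regions, and it follows that $\psi c'\in\{c,c'\}$.

For two $2$-curves in positive genus, use nonseparating curves $x$ and (ii). The only other case is that of two nonseparating curves whose union separates. A complementary region of positive genus is filled by its nonseparating curves, to which (i) applies. If $n\ge3$, a planar region with at least two punctures is filled by $2$-curves, to which (ii) applies. If $n=2$, a twice-punctured annulus is filled by the curves $x$ separating its punctures and its boundary curves. The pairs $c,x$ and $c',x$ then bound once-punctured annuli, and have just been treated.
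\end{proof}

\begin{prop}\label{rigid}
Every permutation of $\vO$ that preserves disjointness in both directions is induced by a unique element of $\Mode(\Sigma)$.
\end{prop}

\begin{proof}
In the exceptional case we have $g\ge2$ and $n=2$, and $\vO$ is the set of nonseparating curves. The statement is then a theorem of Irmak \cite[Theorem 1.4]{Irmak}.

Otherwise we recover the remaining curves as joins, as in \cite{BM}. For $A\subseteq\vO$, let $A^\circ$ be the set of outer curves outside $A$ that miss every curve of $A$. Consider unordered pairs $\{A,B\}$ with $A^\circ=B$ and $B^\circ=A$, such that each set has at least two elements and connected union.

A curve that is not outer gives such a pair, namely the sets of outer curves in its two sides. Conversely, given such a pair, let $R$ be the region filled by $A$. An outer curve of $\partial R$ would lie in $B$ and cross no other curve of $B$. So every curve of $\partial R$ is separating and not outer. Each complementary region of $R$ then contains curves of $B$, so there is only one. Hence the pair comes from the single curve $\partial R$.

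An outer curve misses the curve of $\{A,B\}$ if and only if it lies in $A\cup B$. The curves of two pairs miss each other if and only if a member of one pair is contained in a member of the other. So our permutation extends uniquely to an automorphism of $\vC(\Sigma)$. Since $\chi(\Sigma)\le-3$, the natural map $\Mode(\Sigma)\to\Aut\vC(\Sigma)$ is an isomorphism by Ivanov \cite{IV}, Korkmaz \cite{KOR} and Luo \cite{Luo}.
\end{proof}

\section{Geometric normal subgroups}\label{geometric}

\subsection{Completing the proof}
We return to the original group $N$, noting that $\Comm N=\Comm(N\cap P)=G$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha\colon N_1\to N_2$ be an isomorphism between finite index subgroups of $N$. By Propositions \ref{disjoint} and \ref{rigid}, it acts on $\vO$ as some $f\in\Mode(\Sigma)$. Let $k\in N_1$. Conjugation by $k$ is an element of $G$ that acts on $\vO$ as $k$ does. Its conjugate by $\alpha$ is conjugation by $\alpha(k)$. Hence $\alpha(k)$ and $fkf^{-1}$ agree on $\vO$, and so they are equal. Any other mapping class inducing $\alpha$ agrees with $f$ on $\vO$, which gives uniqueness.

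If $N$ is normal in $\Mode(\Sigma)$, this shows that both $\Mode(\Sigma)\to\Aut N$ and $\Mode(\Sigma)\to\Comm N$ are bijective.
\end{proof}

\subsection{Sharpness}
Two subsurfaces \emph{overlap} if the boundary of each component of either one cuts each component of the other. We use the following case of \cite[Theorem 1.1]{CMM}. Take a $\Mod(\Sigma)$-invariant family of pairwise overlapping subsurfaces without annular components. Choose one partial pseudo-Anosov element for each orbit of components, supported on a member of that orbit. Then the normal closure in $\Mod(\Sigma)$ of suitable powers of these elements is a free product of groups $(F_\infty)^b$. Here $F_\infty$ is the free group of countably infinite rank, and $b$ is the number of components of a member of the family.

\begin{proof}[Proof of Theorem \ref{sharp}]
Theorem \ref{main} shows that (1) implies (2). Suppose that (1) fails, and consider the members of $\vA$ that are minimal under inclusion. Two distinct minimal members are not nested, so they are complementary or they overlap. Grouping complementary pairs together gives an invariant family of pairwise overlapping subsurfaces.

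We obtain a normal subgroup $N$ that is a free product of copies of $F_\infty$ and $F_\infty\times F_\infty$. Every member of $\vA$ contains a minimal one, and so supports a nontrivial element of $N$. Since $\Aut N$ is uncountable, (2) fails.
\end{proof}

\subsection{Applications to closed surfaces and the Johnson filtration}\label{applications}

\begin{proof}[Proof of Corollary \ref{closed}]
The sides $X$ and $X^*$ have the same boundary, so $X^*$ has larger genus. Remove from $X^*$ a collar of one boundary curve together with the excess handles. This leaves a side in the $\Mod(\Sigma)$-orbit of $X$ that is disjoint from $X$ and not complementary to it. So Theorem \ref{main} applies.

Now let $k=\hat g(N)$. By the definition in \cite{BM}, there are a pure element of $N$ and a connected subsurface $Q$ of a copy of $\Sigma^1_{k,0}$ with the following property. One Nielsen--Thurston component of the element is non-peripheral in $Q$, and the others are disjoint from $Q$. The commutator trick of Lemma \ref{active} gives a nontrivial element of $N$ supported in $Q$. If $g\ge2k+1$ then $|\chi(\Sigma_{k,0}^1)|=2k-1<g-1$, as required.
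\end{proof}

\begin{proof}[Proof of Corollary \ref{johnson}]
A side homeomorphic to $\Sigma_{0,3}^1$, $\Sigma_{1,1}^1$ or $\Sigma_{1,0}^2$ contains two crossing curves that each separate $\Sigma$. Powers of their twists generate a nonabelian free subgroup of $\vJ_1(\Sigma)$. For $k\ge1$ the quotient $\vJ_1(\Sigma)/\vJ_k(\Sigma)$ is nilpotent, so this free group meets $\vJ_k(\Sigma)$ nontrivially.

If $\chi(\Sigma)\le-5$ then $\Sigma$ contains two disjoint sides of these types:
\[
\begin{array}{c|ccccc}
g&0&1&2&3&\ge4\\ \hline
X&\Sigma_{0,3}^1&\Sigma_{0,3}^1&\Sigma_{1,1}^1&\Sigma_{1,1}^1&\Sigma_{1,0}^2\\[2pt]
Y&\Sigma_{0,3}^1&\Sigma_{1,1}^1&\Sigma_{1,1}^1&\Sigma_{1,0}^2&\Sigma_{1,0}^2
\end{array}
\]
They are not complementary, because $\chi(X)+\chi(Y)=-4$. The result follows from Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Beh} J. Behrstock. Asymptotic geometry of the mapping class group and Teichm\"uller space. \emph{Geom. Topol.} 10, 2006.

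\bibitem{BP} C. Bonatti and L. Paris. Roots in the mapping class groups. \emph{Proc. Lond. Math. Soc.} 98, 2009.

\bibitem{Bow} B. H. Bowditch. Tight geodesics in the curve complex. \emph{Invent. Math.} 171, 2008.

\bibitem{Sep} T. E. Brendle and D. Margalit. Commensurations of the Johnson kernel. \emph{Geom. Topol.} 8:1361--1384, 2004.

\bibitem{BM} T. E. Brendle and D. Margalit. Normal subgroups of mapping class groups and the metaconjecture of Ivanov. \emph{J. Amer. Math. Soc.} 32:1009--1070, 2019.

\bibitem{CB} A. J. Casson and S. A. Bleiler. \emph{Automorphisms of surfaces after Nielsen and Thurston}. Cambridge University Press, 1988.

\bibitem{CLM} M. Clay, C. J. Leininger, and J. Mangahas. The geometry of right-angled Artin subgroups of mapping class groups. \emph{Groups Geom. Dyn.} 6, 2012.

\bibitem{CMM} M. Clay, J. Mangahas, and D. Margalit. Right-angled Artin groups as normal subgroups of mapping class groups. \emph{Compos. Math.} 157, 2021. arXiv:2001.10587.

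\bibitem{FI} B. Farb and N. V. Ivanov. The Torelli geometry and its applications: research announcement. \emph{Math. Res. Lett.} 12:293--301, 2005.

\bibitem{FM} B. Farb and D. Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem{Gabai} D. Gabai. Almost filling laminations and the connectivity of ending lamination space. \emph{Geom. Topol.} 13:1017--1041, 2009.

\bibitem{Irmak} E. Irmak. Complexes of nonseparating curves and mapping class groups. \emph{Michigan Math. J.} 54:81--110, 2006.

\bibitem{IvBook} N. V. Ivanov. \emph{Subgroups of Teichm\"uller modular groups}. American Mathematical Society, 1992.

\bibitem{IV} N. V. Ivanov. Automorphisms of complexes of curves and of Teichm\"uller spaces. \emph{Int. Math. Res. Not.} (14):651--666, 1997.

\bibitem{KLS} A. Kent, C. J. Leininger, and S. Schleimer. Trees and mapping class groups. \emph{J. Reine Angew. Math.} 637, 2009. arXiv:math/0611241.

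\bibitem{Kida} Y. Kida. Automorphisms of the Torelli complex and the complex of separating curves. \emph{J. Math. Soc. Japan} 63, 2011.

\bibitem{KOR} M. Korkmaz. Automorphisms of complexes of curves on punctured spheres and on punctured tori. \emph{Topology Appl.} 95, 1999.

\bibitem{Luo} F. Luo. Automorphisms of the complex of curves. \emph{Topology} 39, 2000.

\bibitem{Man} J. Mangahas. Uniform uniform exponential growth of subgroups of the mapping class group. \emph{Geom. Funct. Anal.} 19, 2010.

\bibitem{MM1} H. A. Masur and Y. N. Minsky. Geometry of the complex of curves I: Hyperbolicity. \emph{Invent. Math.} 138:103--149, 1999.

\bibitem{MM2} H. A. Masur and Y. N. Minsky. Geometry of the complex of curves II: Hierarchical structure. \emph{Geom. Funct. Anal.} 10, 2000.

\bibitem{ML} A. McLeay. Geometric normal subgroups in mapping class groups of punctured surfaces. \emph{New York J. Math.} 25:839--888, 2019. arXiv:1810.00742.

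\bibitem{MLbraid} A. McLeay. Normal subgroups of the braid group and the metaconjecture of Ivanov. arXiv:1801.05209.

\bibitem{RS} K. Rafi and S. Schleimer. Curve complexes are rigid. \emph{Duke Math. J.} 158, 2011.

\bibitem{Wright} A. Wright. Spheres in the curve graph and linear connectivity of the Gromov boundary. arXiv:2304.03004.

\end{thebibliography}

\end{document}
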